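\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Sol}{\mathsf S}
\newcommand{\e}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Coupled KPZ equations from deterministic initial data]{Derivation of coupled KPZ equations from multi-lane exclusion processes with deterministic initial data}
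\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weakly asymmetric exclusion processes with several interacting lanes on a ring, started from a deterministic configuration. The rescaled initial heights are only required to converge and to be bounded in $C^\alpha$ for some $\alpha>0$. When the characteristic speeds agree, the heights converge to the solution of a coupled KPZ equation with the given initial value, and every equation with trilinear coupling arises in this way. When the speeds differ and are non-resonant, the slopes converge to independent equations, one for each speed. The main estimate states that at any positive macroscopic time, off an event of small probability, the law of the system has an $L^2$ density with respect to equilibrium which is bounded uniformly in the size of the ring.
\end{abstract}

\maketitle

\noindent{\it Keywords:} multi-species exclusion, weakly asymmetric, non-equilibrium fluctuations, coupled KPZ, Boltzmann-Gibbs principle, logarithmic Sobolev inequality

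\smallskip
\noindent{\it 2020 Mathematics Subject Classification.} 60K35, 82C22, 60H17

\section{Introduction}

Our aim is to derive coupled KPZ equations from particle systems with several conserved quantities which start from a fixed configuration, for instance a flat one. With one conserved quantity, such a theorem goes back to Bertini and Giacomin \cite{BG}. Their microscopic Cole-Hopf transform has since been adapted to perturbations of the simple exclusion process \cite{DT}, \cite{Y1}, \cite{Y2}, and convergence for the simple exclusion process has been reproved with regularity structures \cite{HMW}. Ferrari, Sasamoto and Spohn \cite{FSS} pointed out that no corresponding theorem was available for several components.

Bernardin, Funaki and Sethuraman \cite{BFS} supplied one in equilibrium, for multi-species zero-range processes whose characteristic speeds coincide. Their idea is to replace the microscopic currents by a quadratic form in the averaged densities, through a multi-component version of the second order Boltzmann-Gibbs principle of \cite{GJ}, \cite{GJS}, and then to invoke the uniqueness of energy solutions \cite{GP}. Many other models have now been treated, with equal or with distinct speeds: see \cite{ABGS}, \cite{BM}, \cite{CCGO}, \cite{CGMO}, \cite{DS}, \cite{Ha}. These results all concern stationary systems. The method tolerates initial laws of bounded relative entropy \cite{GJS}, but a deterministic configuration on $N$ sites has entropy of order $N$. Moreover, the scalar tools for leaving equilibrium are missing, since a coupled KPZ equation has in general neither a Cole-Hopf transform nor a comparison principle.

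Our main result, Theorem \ref{main}, is a multi-component Bertini-Giacomin theorem on the ring. It holds for exclusion processes on $n$ lanes with any local drift of order $N^{-1/2}$ that preserves the Bernoulli measures, a class which produces every coupled KPZ equation with trilinear coupling. The initial profile may have any positive H\"older exponent, which is the whole range in which the equation is solved in \cite{FH}. Distinct characteristic speeds are allowed if they are non-resonant, and then the modes decouple. To our knowledge, no convergence to a coupled KPZ equation was known for a particle system with deterministic initial data. For $n=1$, the configuration dependent part of our drift is larger by a factor $N^{1/2}$ than in \cite{Y2}, where, on the other hand, no invariant measure needs to be known.

The proof rests on Theorem \ref{density}: after an arbitrarily short macroscopic time, the height has barely moved, but the law of the configuration is already comparable to equilibrium. To show this, we turn the Boltzmann-Gibbs replacement of \cite{BFS} into an inequality at the level of exponential moments. In that form it can be used under laws whose entropy diverges, and it lets us lower the entropy step by step along dyadic times.

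Some restrictions should be stated at once. We work on the ring, and the symmetric part of the dynamics has constant rates, so the zero-range models of \cite{BFS} are not covered. Narrow wedge data are not treated either.

After the notation and an informal summary, Section \ref{model} describes the model and Section \ref{results} states the results. Theorem \ref{main} is proved in Section \ref{proofs} and Theorem \ref{density} in Section \ref{sec:density}. Both rely on three estimates which are shown in Section \ref{sec:blocks}. Section \ref{sec:tri} verifies the trilinear condition and gives examples.

\section*{Notation}

Let $\T=\R/\Z$ and $\T_N=\Z/N\Z$. A function $f$ on $\T_N$ is identified with the step function $z\mapsto f(\lfloor Nz\rfloor)$ on $\T$, and called a lattice function. The pairing in $L^2(\T)^n$ is $\langle\cdot,\cdot\rangle$. The backward difference, centered difference and Laplacian of mesh $1/N$ are $\nabla_N$, $\nabla_N^c$ and $\Delta_N$. For a lattice function, $[f]_\alpha$ is the H\"older seminorm over the points of $N^{-1}\Z/\Z$. For $R\in N^{-1}\N$ and $0<\ell\le1$, put
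$$
\varrho_Rf(z)=\frac1{NR}\sum_{k=0}^{NR-1}f(z-k/N),\qquad
\|f\|_{p,\ell}=\sup_{|I|=\ell}\|f\|_{L^p(I)},
$$
where the supremum is over arcs. Powers of $\varrho_R$ are compositions. Positive constants $c,C$ may change from line to line and never depend on $N$.

\subsection{Summary of the derivation}

This subsection is heuristic. Let $u$ be the rescaled slope and $F$ the nonlinear part of the current, which plays the role of $u^2$. Suppose that at a small time $t$ the law has entropy $K$. We want to bound the entropy at time $2t$.

The replacement of $F$ by a quadratic form in the average $\bar u$ of $u$ over a length $r$ holds up to an error whose total mass in space-time is of order $r^2K$, even if all the entropy is spent in one place. At resolution $r$, this error moves the height by at most $rK$. The noise makes $|\bar u|^2$ of order $1/r$, which moves the height by $t/r$. If $K\ll1/t$, then $r$ can be chosen to make both small. The averaged slope then solves a small perturbation of the heat equation, which can be controlled without renormalization and without any sign condition on the nonlinearity.

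On the longer scale $\sqrt t$, the height therefore oscillates by about $t^{\alpha/2}$, as the initial profile does. Entropy on shorter scales is dissipated within time $t$, and what remains is of order $t^{-1+\alpha}$. This is again much less than $1/t$, so the argument can be repeated up to a macroscopic time.

\section{Model}\label{model}

A configuration is $\eta=(\eta^i_x)\in\{0,1\}^{\T_N\times\{1,\dots,n\}}$, where $i$ labels the lane. Let $(\tau_x\eta)_y=\eta_{x+y}$, and let $\nabla^i_xg(\eta)$ be the change in $g$ when $\eta^i_x$ and $\eta^i_{x+1}$ are exchanged. For large $N$, the process $\eta_t$ has generator
\begin{equation}\label{gen}
\mathcal L_Ng=N^2\sum_{i=1}^n\sum_{x\in\T_N}\Big\{1+N^{-1/2}c_i(\tau_x\eta)(\eta^i_x-\eta^i_{x+1})\Big\}\nabla^i_xg .
\end{equation}
Throughout, we assume:
\begin{itemize}
\item[(LOC)] Each $c_i$ is a local function which does not depend on $\eta^i_0,\eta^i_1$.
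\item[(INV)] There is a local function $\phi$ such that $\sum_ic_i(\eta)(\eta^i_0-\eta^i_1)=\phi(\eta)-\phi(\tau_1\eta)$.
\end{itemize}
No monotonicity is imposed on the $c_i$.

\subsection{Invariant measure and characteristic speeds}

Fix rational densities $\rho\in(0,1)^n$, and let $N$ run through the integers with $N\rho\in\N^n$. We consider only configurations with $N\rho_i$ particles in lane $i$, and denote by $\nu$ the uniform measure on them. The law of the process started from $\nu$ is $\P_\nu$.

The function $b=c_i(\tau_x\eta)(\eta^i_x-\eta^i_{x+1})$ changes sign under the exchange, so $E_\nu[b(f\nabla^i_xg+g\nabla^i_xf)]=-2E_\nu[bfg]$. By (INV), the sum of $b$ over $x$ and $i$ vanishes. Hence $\nu$ is invariant, the time-reversed process is obtained by replacing $c_i$ with $-c_i$, and
$$
E_\nu[g(-\mathcal L_N)g]=N^2D(g),\qquad D(g)=\frac12\sum_{i,x}E_\nu[(\nabla^i_xg)^2].
$$

Put $\chi_i=\rho_i(1-\rho_i)$, $\xi^i_x=\chi_i^{-1/2}(\eta^i_x-\rho_i)$, and $\xi_A=\prod_{(x,i)\in A}\xi^i_x$ for a finite set $A\subset\Z\times\{1,\dots,n\}$. Every local function is a finite linear combination of these monomials. The normalized asymmetric current is $J^i=\chi_i^{-1/2}c_i(\eta)(\eta^i_0-\eta^i_1)^2$. Let $j(w)$ be the mean of $J$ under the Bernoulli measure with densities $\rho_i+\sqrt{\chi_i}\,w_i$, and expand
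$$
j(w)=j(0)+Vw+\Gamma(w,w)+O(|w|^3),
$$
with $\Gamma:\R^n\times\R^n\to\R^n$ symmetric and bilinear. The matrix $V$ is symmetric, by Proposition \ref{tri}. Its distinct eigenvalues $v$ are the characteristic speeds, and $\Pi_v$ denote the orthogonal projections on its eigenspaces. Define
$$
\bar\Gamma(w,w')=\sum_v\Pi_v\Gamma(\Pi_vw,\Pi_vw').
$$
The same proposition shows that $\bar\Gamma$ satisfies the trilinear condition: $w\cdot\bar\Gamma(w',w'')$ is symmetric in its three arguments. We will refer to two further conditions.
\begin{itemize}
\item[(FC)] $V$ has only one eigenvalue.
\item[(NR)] If $v,v',v''$ are three distinct eigenvalues, then $(v-v')/(v-v'')$ is irrational.
\end{itemize}
The first is the Frame condition of \cite{BFS}, under which $\bar\Gamma=\Gamma$. The second is weaker, and always holds if $n\le2$.

\subsection{Heights}

The slope is the lattice function $u_t=\sqrt N\,\xi(\eta_t)$. The height $h_t$ is an $\R^n$-valued lattice function with $\nabla_Nh_t=u_t$. Given $h_0$, it evolves as follows. A jump from $x$ to $x+1$ in lane $i$ lowers $h^i$ at $x$ by $(N\chi_i)^{-1/2}$, the opposite jump raises it by the same amount, and between jumps $h$ grows with the constant velocity $Nj(0)$. We observe each mode in its own frame:
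$$
\HH^N_t(z)=\sum_v\Pi_vh_t(z+v\sqrt N\,t).
$$

\subsection{Logarithmic Sobolev inequality}

For an interval $B\subset\T_N$, let $D_B$ be the part of $D$ from bonds inside $B$, and let $\F_B$ be generated by the configuration outside $B$. Given $\F_B$, the lanes in $B$ are independent, and each is uniform among configurations with a fixed number of particles. By \cite[Theorem 4]{LY} and tensorization,
\begin{equation}\label{LSI}
E_\nu\big[\Ent_{\nu(\cdot|\F_B)}(g^2)\big]\le C|B|^2D_B(g),
\end{equation}
where $\Ent_\mu(f)=E_\mu[f\log f]-E_\mu[f]\log E_\mu[f]$.

\section{Results}\label{results}

\subsection{The limit equation}

Let $W$ be a cylindrical Wiener process on $L^2(\T)^n$. The coupled KPZ equation is
\begin{equation}\label{KPZ}
\partial_t\HH=\Delta\HH-\bar\Gamma(\nabla\HH,\nabla\HH)+\sqrt2\,\dot W .
\end{equation}
To give it a meaning, take a smooth even probability density $G$ supported in $[-1,1]$. Write $G_\e=\e^{-1}G(\cdot/\e)$ and $\operatorname{tr}\bar\Gamma=\sum_i\bar\Gamma(e_i,e_i)$, where $(e_i)$ is the standard basis, and consider
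\begin{equation}\label{approx}
\partial_t\mathsf h^\e=\Delta\mathsf h^\e-G_\e*G_\e*\big\{\bar\Gamma(\nabla\mathsf h^\e,\nabla\mathsf h^\e)-\|G_\e\|_2^2\operatorname{tr}\bar\Gamma\big\}+\sqrt2\,G_\e*\dot W .
\end{equation}
The next statement is due to Funaki and Hoshino \cite[Theorems 1.1--1.3 and Section 2]{FH}. Global existence for every initial value uses also \cite[Proposition 5.4]{HM}.

\begin{prop}\label{FH}
Let $0<\beta<1/2$. If $\mathsf h^\e_0\to\mathsf h$ in $C^\beta(\T)^n$, then $\mathsf h^\e$ converges in probability in $C([0,T],C^\beta(\T)^n)$, for each $T$, to a limit $\Sol(\mathsf h,W)$. In the same topology, $\Sol(\mathsf h,W)$ is continuous in probability as a function of $\mathsf h\in C^\beta(\T)^n$.
\end{prop}

We call $\Sol(\mathsf h,W)$ the solution of \eqref{KPZ}, and fix a jointly measurable version which commutes with adding constants to $\mathsf h$. Since $\bar\Gamma$ does not couple different eigenspaces, the processes $\Pi_v\Sol(\mathsf h,W)$ are independent for deterministic $\mathsf h$.

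\subsection{Fluctuations from deterministic initial data}

\begin{theorem}\label{main}
Let the initial heights $h_0=h_0^N$ be deterministic, with $\sup_N[h^N_0]_\alpha<\infty$ for some $\alpha>0$ and $h_0^N\to\mathsf h$ uniformly.

{\rm(i)} Under {\rm(FC)}, $\HH^N$ converges in law to $\Sol(\mathsf h,W)$ in the Skorokhod space $D([s,T],\mathcal D'(\T)^n)$, for all $0<s<T$. At finitely many fixed times, and with linearly interpolated heights, the convergence holds jointly in $C(\T)^n$.

{\rm(ii)} Under {\rm(NR)}, the same is true after the spatial means are subtracted from $\HH^N$ and from $\Sol(\mathsf h,W)$. In particular, the density fluctuation fields $\nabla_N\HH^N$ converge to $\nabla\Sol(\mathsf h,W)$.
\end{theorem}

Every H\"older continuous $\mathsf h$ is admissible: mollify it on the scale $N^{-1/4}$ and round. Since $\alpha$ may be decreased, we assume from now on that $\alpha<1/2$. The key estimate needs neither (FC) nor (NR).

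\begin{theorem}\label{density}
Given $\alpha\in(0,1/2)$ and $\Theta<\infty$, there are $\delta_0>0$ and $C<\infty$ with the following property. If $\delta\le\delta_0$, $N\ge2/\delta$, and $h_0$ is deterministic with $[h_0]_\alpha\le\Theta$, then there is an event $\G$, determined by the process up to time $\delta$, such that $\P(\G^c)\le C\delta$ and:
\begin{itemize}
\item[(a)] the density $f$ of $\P(\G,\eta_\delta\in\cdot)$ with respect to $\nu$ satisfies $\log E_\nu[f^2]\le\delta^{-1+3\alpha/4}$;
\item[(b)] on $\G$, we have $\|\HH^N_\delta-h_0\|_\infty\le C\delta^{\alpha/16}$ and $[h_\delta]_{1/4}\le C\delta^{-1/2}$.
\end{itemize}
\end{theorem}

\begin{rem}
By (a) and the Schwarz inequality, a sequence of events which concern the process after a fixed positive time, and whose $\P_\nu$-probability tends to zero, also has vanishing probability when we start from $h_0$. This includes events which depend on microscopic details.
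\end{rem}

\section{Proofs}\label{proofs}

We compute the stochastic differentials, state the three estimates on which everything rests, and identify the limit in equilibrium. Theorem \ref{main} is then deduced from Theorem \ref{density}. To prove (i) and (ii) together, we agree that if (FC) fails, then in this section all test functions $\varphi$ have mean zero and all heights are taken modulo constants.

\subsection{Stochastic differentials}

Let $\hat J=J-j(0)-\frac12V(\xi_0+\xi_1)$, and let $F_t$ be the lattice function $x\mapsto N\hat J(\tau_x\eta_t)$. Note that $|F|\le CN$. Replacing each $\xi^i_x$ by $w_i$ in the monomial expansion of $\hat J$ gives $j(w)-j(0)-Vw$. Therefore $\hat J$ has no constant term, its linear part is a combination of the gradients $\xi^i_y-\xi^i_{y+1}$, and its quadratic part becomes $\Gamma(w,w)$ under this substitution.

From \eqref{gen},
\begin{equation}\label{dh}
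dh_t=\big(\Delta_Nh_t-\sqrt N\,V\nabla^c_Nh_t-F_t\big)dt+dM_t .
\end{equation}
For deterministic $\psi_s$, the martingale $\int\langle\psi_s,dM_s\rangle$ has jumps at most $CN^{-3/2}\|\psi_s\|_\infty$ and predictable quadratic variation at most $C\int\|\psi_s\|_2^2ds$, whatever the initial law.

For a smooth $\varphi:\T\to\R^n$, set $\varphi_t=\sum_v\Pi_v\varphi(\cdot-v\sqrt Nt)$, so that $\HH^N_t(\varphi)=\langle h_t,\varphi_t\rangle$ and $\|\varphi_t\|_2=\|\varphi\|_2$. The function $(\partial_t+\Delta_N+\sqrt NV\nabla_N^c)\varphi_t-\varphi_t''$ has mean zero and is $O(N^{-3/2})$, while $h_t$ oscillates by at most $C\sqrt N$. Thus
\begin{equation}\label{decomp}
\HH^N_t(\varphi)=\HH^N_0(\varphi)+\int_0^t\HH^N_s(\varphi'')ds-\B^N_t(\varphi)+\M^N_t(\varphi)+O(t/N),
\end{equation}
where $\B^N_t(\varphi)=\int_0^t\langle\varphi_s,F_s\rangle ds$ and $\M^N_t(\varphi)=\int_0^t\langle\varphi_s,dM_s\rangle$. Since $E_\nu[(\eta^i_0-\eta^i_1)^2]\to2\chi_i$, the law of large numbers gives
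\begin{equation}\label{QV}
\langle\M^N(\varphi)\rangle_t\to2t\|\varphi\|_2^2\quad\text{in }L^2(\P_\nu).
\end{equation}

\subsection{Boltzmann-Gibbs principles and a smoothing estimate}

The first estimate is the counterpart for our model of the principle in \cite{BFS}. Write $Q_a(u)=\Gamma(G_a*u,G_a*u)-\|G_a\|_2^2\operatorname{tr}\Gamma$, and define $\bar Q_a$ in the same way from $\bar\Gamma$.

\begin{prop}\label{BG2}
For $a\le1/10$ and $s,t\le T$, with $C=C(\varphi,G,T)$,
\begin{gather}
\limsup_{N\to\infty}\E_\nu\Big[\sup_{t\le T}\Big|\B^N_t(\varphi)-\int_0^t\langle\varphi_s,Q_a(u_s)\rangle ds\Big|^2\Big]\le Ca,\label{BGa}\\
\E_\nu\big[|\B^N_t(\varphi)-\B^N_s(\varphi)|^2\big]\le C|t-s|^{4/3}.\label{BGb}
\end{gather}
\end{prop}

The second gives up the exact quadratic form in exchange for exponential moments, which follow from it by the Feynman-Kac formula.

\begin{prop}\label{BGexp}
There are $c_0,C_0>0$ with the following property. Let $r\in N^{-1}\N$ with $r\le c_0$. Let $\psi$ be an $\R^n$-valued lattice function, and let $\omega$ satisfy $|\psi|\le\omega\le c_0r^{-2}$ and $\omega(z)\le e^{|z-z'|/r}\omega(z')$ on $\T$. Then, for all $g$,
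$$
E_\nu\Big[g^2\Big\{\langle\psi,F\rangle-C_0\int_\T\omega\,\big(r^{-1}+|\varrho_r^3u|^2\big)dz\Big\}\Big]\le N^2D(g).
$$
\end{prop}

The third says that the density is smoothed out as long as the averaged slope stays under control.

\begin{prop}\label{smooth}
Let $L\in N^{-1}\N$ with $L\le c_0$. Start the process from a sub-probability measure $f\nu$, restrict it to the event $\int_0^t\|\varrho_L^3u_s\|_2^2ds\le bL^2$, and let $f'\nu$ be the resulting law of $\eta_t$. Then
$$
\log E_\nu[f'^2]\le2b+C/L+e^{-ct/L^2}\log^+E_\nu[f^2].
$$
\end{prop}

These three propositions are proved in Section \ref{sec:blocks}.

\subsection{Tightness and identification in equilibrium}

\begin{defn}\label{energy}
A process $\Y\in C([0,T],\mathcal D'(\T)^n)$ is a \emph{stationary energy solution} with coupling $\bar\Gamma$ if:
\begin{itemize}
\item[(i)] each $\Y_t$ is a standard white noise with its constant mode removed;
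\item[(ii)] as $a\downarrow0$, $\int_0^t\langle\varphi,\bar Q_a(\Y_s)\rangle ds$ converges in $L^2$, uniformly in $t$, to a process $\A_t(\varphi)$ which has zero quadratic variation and does not depend on $G$;
\item[(iii)] $\Y_t(\varphi)-\Y_0(\varphi)-\int_0^t\Y_s(\varphi'')ds-\A_t(\varphi')$ is a martingale with quadratic variation $2t\|\varphi'\|_2^2$;
\item[(iv)] $\Y_{T-\cdot}$ satisfies (iii), with $-\bar\Gamma$ in place of $\bar\Gamma$, in its own filtration.
\end{itemize}
\end{defn}

For trilinear $\bar\Gamma$, such a process is unique in law \cite{GP}; see also \cite[Section 3]{BFS} and \cite{GPP}. We will need the limit in equilibrium jointly with its noise.

\begin{prop}\label{stat}
Assume {\rm(NR)} and fix $\delta\ge0$. Under $\P_\nu$, with the normalization $\int h_\delta=0$, the pair $(\HH^N_{\delta+t},\M^N_{\delta+t}-\M^N_\delta)_{t\le T}$ converges in law to $(\Sol(\mathsf b,W),\sqrt2\,W)$. Here $\mathsf b$ is an $\R^n$-valued Brownian bridge minus its spatial mean, independent of $W$.
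\end{prop}

\begin{proof}
The value of $\delta$ only adds time-independent shifts to the frames. These play no role below, so we take $\delta=0$.

\smallskip
{\it Step 1. Tightness.} By \eqref{QV} and the martingale central limit theorem, $\M^N\to\sqrt2\,W$, with $W$ a Wiener process in the filtration of any joint limit. By the central limit theorem for sampling without replacement, $\Y^N_t=\nabla_N\HH^N_t$ converges for each $t$ to the white noise in (i). Now \eqref{decomp}, \eqref{BGb}, and the criteria of Kolmogorov and Mitoma show that $(\HH^N,\B^N,\M^N)$ is tight, with continuous limits. Let $(\HH,\B,\sqrt2\,W)$ be a limit point, and $\Y=\nabla\HH$.

\smallskip
{\it Step 2. The nonlinear term.} Expand $\langle\varphi_s,\Gamma(G_a*u_s,G_a*u_s)\rangle$ in Fourier series. It is the sum over $v,v',v''$ and $k,l\in\Z\setminus\{0\}$ of
$$
e^{2\pi\mathrm i\sqrt Ns\,[k(v-v')+l(v-v'')]}\,\hat G_a(k)\hat G_a(l)\,
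\Pi_v\hat\varphi(-k-l)\cdot\Gamma\big(\Pi_{v'}\hat\Y^N_s(k),\Pi_{v''}\hat\Y^N_s(l)\big).
$$
The series converges in $L^2(\P_\nu)$ uniformly in $N$ and $s$. If (FC) fails, only $k+l\ne0$ contributes, and by (NR) the square bracket then vanishes only for $v=v'=v''$. As the Fourier coefficients of $\Y^N$ are tight with continuous limits, the time integrals of all other terms tend to zero by the Riemann-Lebesgue lemma. Crossed terms are removed in a similar way in \cite{ABGS}, \cite{CGMO}. The terms with $v=v'=v''$ add up to the expression with $\bar\Gamma$.

Hence \eqref{BGa} gives (ii) with $\A=\B$, the quadratic variation being zero by \eqref{BGb}, and \eqref{decomp} becomes
\begin{equation}\label{weak}
\HH_t(\varphi)=\HH_0(\varphi)+\int_0^t\HH_s(\varphi'')ds-\A_t(\varphi)+\sqrt2\,W_t(\varphi).
\end{equation}
This gives (iii). The reversed particle system has $-V$ and $-\Gamma$ in place of $V$ and $\Gamma$, and the same argument applied to it gives (iv). So $\Y$ is a stationary energy solution.

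\smallskip
{\it Step 3. The pathwise solution.} We check that $\Sol(\mathsf b,W)$ also satisfies \eqref{weak} and that its gradient is a stationary energy solution. This is the argument of \cite{GuJ}. Let
$$
\partial_tw=\Delta w-\nabla G_\e*\bar Q_\e(w)+\sqrt2\,\nabla\dot W,\qquad w_0=\nabla\mathsf b .
$$
After projection on finitely many Fourier modes, the nonlinear vector field is divergence free, and it is orthogonal to $w$ by the trilinear condition. So the projected dynamics preserve white noise, and time reversal changes the sign of $\bar\Gamma$. For fixed $\e$ the field is smoothing and locally Lipschitz, and both properties survive the removal of the projection.

The forward-backward martingale inequality of \cite{GuJ} now bounds, for $\e\le a$, the quantity $\E\sup_{t\le T}|\int_0^t\langle\varphi,\bar Q_\e(w_s)-\bar Q_a(w_s)\rangle ds|^2$ by
$$
CT\sum_{k,l\ne0}|\hat\varphi(k+l)|^2\,\frac{|\hat G_\e(k)\hat G_\e(l)-\hat G_a(k)\hat G_a(l)|^2}{k^2+l^2}\le CTa\|\varphi\|_2^2 .
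$$
Here the fraction is at most $C\min(a^2,k^{-2})$, also if the two mollifiers come from different $G$. This is the analogue of \eqref{BGa}. Since $\langle\varphi,\bar Q_a(w_s)\rangle$ has $L^2$ norm at most $C/a$, the choice $a=|t-s|^{1/3}$ gives the analogue of \eqref{BGb} in the limit $\e\downarrow0$. Finally, $G_\e*w=\nabla\mathsf h^\e$, where $\mathsf h^\e$ solves \eqref{approx} with initial value $G_\e*\mathsf b$. Proposition \ref{FH} lets us pass to the limit in \eqref{approx} and in the reversed equation for $w$, which proves the claim.

\smallskip
{\it Step 4. Identification.} By uniqueness, $\Y$ has the law of $\nabla\Sol(\mathsf b,W)$. For both processes, \eqref{weak} expresses the nonconstant modes of the noise as the same measurable function of the slope. In turn, $\nabla\Sol(\mathsf b,W)$ is a measurable function of these modes and of $\mathsf b$. Therefore $\Y=\nabla\Sol(\HH_0,W)$ almost surely. Under (FC), the spatial means of $\HH$ and $\Sol(\HH_0,W)$ agree as well, by \eqref{weak} with constant $\varphi$, since $\A$ is a function of the slope.
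\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a small $\delta<s$, and let $\mathbb Q^N=\P(\cdot\,|\G)$ with $\G$ from Theorem \ref{density}. By (a) and the Markov property, the law of $(\eta_t)_{t\ge\delta}$ under $\mathbb Q^N$ has a density with respect to the stationary law which is bounded in $L^2$ uniformly in $N$. The pair
$$
\Big(\HH^N_{\delta+t}-\int h_\delta,\ \M^N_{\delta+t}-\M^N_\delta\Big)_{t\le T}
$$
is a function of this trajectory. By the Schwarz inequality it is tight under $\mathbb Q^N$, and its limit laws are absolutely continuous with respect to the limit in Proposition \ref{stat}. Also, $\int h_\delta$ is bounded by (b).

Let $(\HH_{\delta+\cdot},\sqrt2\,W)$ be a limit point, with the mean $\int h_\delta$ restored. Absolute continuity gives
$$
\HH_{\delta+\cdot}=\Sol(\HH_\delta,W)\quad\text{almost surely}.
$$
Under $\mathbb Q^N$, the increments of $\M^N$ after time $\delta$ still form a martingale, and \eqref{QV} still holds for them in probability. So $W$ is a cylindrical Wiener process independent of $\HH_\delta$.

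By (b), $\|\HH_\delta-\mathsf h\|_\infty\le C\delta^{\alpha/16}$, and $\HH_\delta-\mathsf h$ has norm at most $C\delta^{-1/2}$ in $C^{\alpha/2}$. Interpolation gives $\|\HH_\delta-\mathsf h\|_{C^\beta}\le C\delta^c$ for some $\beta,c>0$ which depend only on $\alpha$. By Proposition \ref{FH} and the time continuity of $\Sol$, the law of $\HH$ on $[s,T]$ tends to that of $\Sol(\mathsf h,W)$ as $\delta\downarrow0$, for any choice of limit points. The total variation distance between $\mathbb Q^N$ and $\P$ is at most $C\delta$, so the convergence in $D([s,T],\mathcal D'(\T)^n)$ follows.

Lastly, Hoeffding's inequality for sampling without replacement and dyadic chaining give, for $b<1/2$,
\begin{equation}\label{holder}
\nu\big([h]_b>\lambda\big)\le C(b)\,e^{-c(b)\lambda^2}.
\end{equation}
With (a), this shows that $[h_t]_{1/4}$ is tight for each $t>0$, whence the convergence in $C(\T)^n$. \qed

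\section{Proof of Theorem \ref{density}: Return to bounded density}\label{sec:density}

In this section, constants may depend on $\alpha$ and $\Theta$, but not on $\delta$.

\subsection{Linear estimates}

Let $P_t=\exp\{t(\Delta_N-\sqrt NV\nabla_N^c)\}$. By \eqref{dh},
\begin{equation}\label{duhamel}
h_t=P_th_0+X_t-y_t,\qquad X_t=\int_0^tP_{t-s}dM_s,\qquad y_t=\int_0^tP_{t-s}F_sds .
\end{equation}
On the range of $\Pi_v$, $P_t$ is convolution with the density $p_t$ of a walk on $N^{-1}\Z$ which jumps by $\pm1/N$ at rates $N^2(1\pm v/(2\sqrt N))$. Densities refer to the measure giving mass $1/N$ to each site. Shifting the contour in the Fourier integral by $\pm\mathrm it^{-1/2}$ gives the usual bounds
$$
|\nabla_N^mp_t(z)|\le Ct^{-(1+m)/2}\exp\{-|z-v\sqrt Nt|/\sqrt t\},\qquad m=0,1,\quad t\ge N^{-2}.
$$
The kernel of $\nabla_N^m\varrho_R^2P_t$ obeys the same bound for all $t\ge0$, with $t+R^2$ in place of $t$ in the prefactor and in the denominator. Indeed, for $t\le R^2$ one puts the derivative on $\varrho_R^2$ and uses the exponential moments of the walk. Cutting the kernel into pieces of length $\ell$, we obtain for $t+R^2\le3\ell^2$ and lattice functions $f$ that
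\begin{equation}\label{heat}
\|\nabla_N\varrho_R^2P_tf\|_{2,\ell}\le\frac{C\|f\|_{1,\ell}}{(t+R^2)^{3/4}},\qquad
\|\varrho_R^2P_tf\|_\infty\le\frac{C\|f\|_{1,\ell}}{(t+R^2)^{1/2}}.
\end{equation}
These norms are translation invariant, so the large speeds $v\sqrt N$ do not appear.

The Burkholder-Rosenthal inequality and the bounds after \eqref{dh} give, for $R^2\le t\le1$, $z\in\T$ and $p\ge2$,
\begin{equation}\label{noise}
\|\nabla_N\varrho_R^3X_t(z)\|_{L^p(\P)}\le C(p)R^{-1/2},\qquad
\|\varrho_R^3X_t(z)\|_{L^p(\P)}\le C(p)t^{1/4}.
\end{equation}
In the first case the quadratic variation is at most $C\int_0^t(s+R^2)^{-3/2}ds$, and the jumps are at most $CN^{-3/2}R^{-2}\le CR^{-1/2}$. In the second, the corresponding bounds are $Ct^{1/2}$ and $CR^{1/2}$.

\subsection{The nonlinear term over short time steps}

Let $t$ be small, $I=(t,2t]$, $\ell=\sqrt t$, and $r\in N^{-1}\N$ with $r\le\ell/\log(1/t)$. For $s\in I$, put $s^-=\max(s-r^2,t)$ and
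$$
\Sigma(s)=\{s,s-r^2,s-2r^2,\dots\}\cap I,\qquad
Y(s)=\int_{s^-}^sP_{s-s'}F_{s'}ds',\qquad
Z(s)=\|\varrho_r^3u_s\|_{2,\ell}.
$$
The next lemma bounds $Y$ pathwise, up to an excess $\mathsf e$. The point is that the \emph{sum} of the excesses over all time steps has an exponential moment.

\begin{lem}\label{excess}
There are variables $\mathsf e(s)\ge0$, determined by the trajectory on $[s^-,s]$, such that
\begin{equation}\label{Y}
\|\varrho_rY(s)\|_{1,\ell}\le C\Big(\int_{s^-}^sZ(s')^2ds'+r\ell+r^2\mathsf e(s)\Big),
\end{equation}
and such that $\mathsf E(s)=\sum_{s'\in\Sigma(s)}\mathsf e(s')$ satisfies $\E_\nu[\exp\mathsf E(s)]\le C$ for each $s\in I$. If $r=1/N$, one may take $\mathsf e=0$.
\end{lem}

\begin{proof}
The last claim follows from $|F|\le CN$. In general, for a functional $\Phi\ge0$ of the trajectory on $[s^-,s]$, let $\mathsf N(\Phi)$ be the norm on $L^2(\nu)$ of the operator $g\mapsto\E[\Phi\,g(\eta_s)\,|\,\eta_{s^-}=\cdot\,]$. It is monotone and sublinear in $\Phi$.

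Let $\mathbf a$ belong to a fixed orthonormal eigenbasis of $V$, with eigenvalue $v$. Let $\sigma$ be a lattice function with $|\sigma|\le1$, supported in an arc $I'$ of length at most $4\ell$. For $s'\in[s^-,s]$,
$$
|P^*_{s-s'}(\sigma\mathbf a)(z)|\le\omega_{s'}(z):=C\exp\big\{-\operatorname{dist}(z+v\sqrt N(s-s'),I')/r\big\},
$$
and $\int\omega_{s'}(r^{-1}+|\varrho_r^3u_{s'}|^2)\le C(\ell/r+Z(s')^2)$. Take $\vartheta=cr^{-2}$ with $c$ so small that Proposition \ref{BGexp} applies to $\vartheta P^*_{s-s'}(\sigma\mathbf a)$ and $\vartheta\omega_{s'}$. The Feynman-Kac evolution with the corresponding potential then decreases the $L^2(\nu)$ norm. Hence
\begin{equation}\label{FK}
\mathsf N\big(\exp\{\vartheta\langle\sigma\mathbf a,Y(s)\rangle-\mathsf q\}\big)\le1,\qquad
\mathsf q=C\vartheta\int_{s^-}^sZ^2+C\ell/r .
\end{equation}

Let $k_0=\lceil2\ell/r\rceil$. Choose at most $C/\ell$ lattice arcs of length $k_0r$ such that each arc of length $\ell$ lies in one of them. On such an arc, the integral of $|\mathbf a\cdot\varrho_rY(s)|$ is the average, over its first $Nr$ lattice points $z$, of
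$$
\sum_{k=0}^{k_0-1}r\,|\mathbf a\cdot\varrho_rY(s)(z+kr)|=\max_\sigma\,\langle\sigma\mathbf a,Y(s)\rangle .
$$
The maximum is over the $2^{k_0}$ functions equal to $\pm1$ on each of the $k_0$ disjoint averaging intervals and to zero elsewhere. We exponentiate, bound maxima by sums, and use Jensen's inequality for the average. By \eqref{FK},
$$
\mathsf N\big(\exp\{n^{-1}\vartheta\|\varrho_rY(s)\|_{1,\ell}-\mathsf q\}\big)\le C\ell^{-1}2^{k_0}\le e^{C_1\ell/r}.
$$
Let $\mathsf e(s)$ be the positive part of $n^{-1}\vartheta\|\varrho_rY(s)\|_{1,\ell}-\mathsf q-(C_1+1)\ell/r$. Then \eqref{Y} holds, and $\mathsf N(e^{\mathsf e(s)})\le1+e^{-\ell/r}$. There are at most $2\ell^2/r^2$ points in $\Sigma(s)$, so the Markov property gives $\E_\nu[\exp\mathsf E(s)]\le(1+e^{-\ell/r})^{2\ell^2/r^2}\le C$.
\end{proof}

\subsection{Induction over dyadic times}

\mbox{}\smallskip

{\it Step 1. Scales and events.} Put $\gamma=\alpha/4<1/8$. Since $N\delta\ge2$, there is an integer $m\ge1$ such that $t_0=2^{-m}\delta$ satisfies $1\le Nt_0^{1-2\gamma}<2$. Define
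$$
t_j=2^jt_0,\quad I_j=(t_j,t_{j+1}],\quad\ell_j=\sqrt{t_j},\quad\Lambda_j=\log(1/t_j),\quad K_j=t_j^{-1+3\gamma}.
$$
Let $r_j$ and $L_j$ be the largest numbers of the form $2^k/N$, $k\ge0$, which do not exceed $t_j^{1-2\gamma}$ and $\ell_j/\Lambda_j$ respectively. Then $r_0=1/N$, and for small $\delta_0$ we have $r_j\le L_j\le c_0$ and
\begin{equation}\label{scales}
t_j/r_j\le2t_j^{2\gamma},\qquad r_jK_j\le t_j^\gamma,\qquad r_j^2K_j/\ell_j\le t_j^{1/2-\gamma}\le t_j^{2\gamma}.
\end{equation}
The objects of Lemma \ref{excess} for $I_j$ and $r_j$ carry the index $j$. Write $\tn f_j=(\int_{I_j}\|f_s\|^4_{2,\ell_j}ds)^{1/4}$. For $0\le j<m$, consider the events
\begin{align*}
\mathcal N_j&=\big\{\tn{\nabla_N\varrho_R^3X}_j\le t_j^{-\gamma/20}(t_j/R)^{1/2}\ \text{ for }R=r_j\text{ and }R=L_j\big\},\\
\mathcal E_j&=\Big\{\mathsf E_j(t_{j+1})\le2K_j,\quad r_j^{-2}\int_{t_{j+1}-r_j^2}^{t_{j+1}}\mathsf E_j(s)^4ds\le(2K_j)^4\Big\},
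\end{align*}
and let $\G_j=\bigcap_{i<j}(\mathcal N_i\cap\mathcal E_i)$.

\smallskip
{\it Step 2. A pathwise bound.} We claim that on $\G_{j+1}$,
\begin{equation}\label{claim}
\tn{\varrho_{r_j}^3u}_j\le t_j^{9\gamma/10},\qquad\tn{\varrho_{L_j}^3u}_j\le C\Lambda_jt_j^{9\gamma/5}.
\end{equation}
Assume the first bound for the indices below $j$. We drop the index $j$ from the scales. Let $R\in\{r,L\}$ and $\bar s\in I_j$, and put
$$
\zeta_R(\bar s)=\Big(\int_t^{\bar s}\|\varrho_R^3u_s\|_{2,\ell}^4ds\Big)^{1/4}.
$$
We apply $\nabla_N\varrho_R^3$ to \eqref{duhamel} at times $s\in(t,\bar s]$ and bound the contribution of each term to $\zeta_R(\bar s)$. That of $X$ is given by $\mathcal N_j$.

The kernel of $\nabla_N\varrho_R^3P_s$ has integral zero, so $\|\nabla_N\varrho_R^3P_sh_0\|_\infty\le Ct^{-1/2+2\gamma}$. The part of $y_s$ coming from $[0,t_0]$ obeys the same bound, because $N\int_0^{t_0}(s-s')^{-1/2}ds'\le2Nt_0t^{-1/2}$ and $Nt_0\le2t_0^{2\gamma}$. These two terms contribute at most $Ct^{2\gamma}$.

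The part of $y_s$ coming from $I_i$, $i\le j$, is the sum of $P_{s-s'}Y_i(s')$ over $s'\in\Sigma_i(s\wedge t_{i+1})$. Since $R/r_i$ is an integer, $\varrho_R$ is $\varrho_{r_i}$ followed by an average of shifts. Also $\|\cdot\|_{1,\ell}\le2(\ell/\ell_i)\|\cdot\|_{1,\ell_i}$. By \eqref{heat} and \eqref{Y}, this part contributes to $\|\varrho_R^3u_s\|_{2,\ell}$ at most
\begin{equation}\label{window}
C\,\frac\ell{\ell_i}\sum_{s'\in\Sigma_i(s\wedge t_{i+1})}(s-s'+R^2)^{-3/4}\Big(\int_{s'^-}^{s'}Z_i^2+r_i\ell_i+r_i^2\mathsf e_i(s')\Big).
\end{equation}

For $i<j$, the induction hypothesis, $\mathcal E_i$ and \eqref{scales} bound the sum of the large parentheses by
\begin{equation}\label{mass}
C\big(\ell_i\,t_i^{9\gamma/5}+\ell_it_i/r_i+r_i^2K_i\big)\le C\ell_i\,t_i^{9\gamma/5}.
\end{equation}
If $i\le j-2$, then $s-s'\ge t/2$. These indices together therefore contribute at most $Ct^{9\gamma/5}$ to $\zeta_R(\bar s)$.

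For $i\in\{j-1,j\}$, the scales are comparable to those with index $j$, and we treat the three terms in \eqref{window} separately.

The first is at most $C\int_{I_i\cap(0,s]}(s-s'+r^2)^{-3/4}Z_i(s')^2ds'$. The kernel has norm at most $C\Lambda$ in $L^{4/3}(0,2t)$, and convolution with it maps $L^2$ to $L^4$ by Young's inequality. The contribution is at most $C\Lambda t^{9\gamma/5}$ for $i=j-1$, and at most $C\Lambda\zeta_r(\bar s)^2$ for $i=j$.

The second is at most $Ct^{1/4}\ell/r$, and contributes at most $Ct/r\le Ct^{2\gamma}$.

The third contributes at most $Cr^2K/R$. For $i=j-1$, this is Minkowski's inequality, as $(\cdot+R^2)^{-3/4}$ has norm at most $1/R$ in $L^4(0,\infty)$. For $i=j$, write $s=s_0-kr^2$ with $s_0\in(2t-r^2,2t]$ and an integer $k\ge0$. The term is a discrete convolution in $k$, so the sum over $k$ of its fourth powers is at most
$$
Cr^8\,\mathsf E_j(s_0)^4\sum_{k\ge0}(kr^2+R^2)^{-3}\le Cr^6R^{-4}\,\mathsf E_j(s_0)^4 .
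$$
It remains to integrate in $s_0$ and use $\mathcal E_j$.

Altogether,
\begin{equation}\label{boot}
\zeta_R(\bar s)\le C\Big\{t^{-\gamma/20}(t/R)^{1/2}+r^2K/R+\Lambda t^{9\gamma/5}+\Lambda\zeta_r(\bar s)^2\Big\}.
\end{equation}
Take $R=r$. If $\zeta_r(\bar s)=t^{9\gamma/10}$, then by \eqref{scales} the right side is at most $Ct^{19\gamma/20}$, which is impossible for small $\delta_0$. As $\zeta_r$ is continuous and starts from zero, the first bound in \eqref{claim} follows. The second is then \eqref{boot} with $R=L$, because $1/4-\gamma/20>9\gamma/5$ and $r^2K/L\le2\Lambda t^{2\gamma}$.

\smallskip
{\it Step 3. Densities.} Let $f_j$ be the density of $\P(\G_j,\eta_{t_j}\in\cdot)$. We claim that
\begin{equation}\label{dens}
\log E_\nu[f_j^2]\le K_j,\qquad1\le j\le m .
\end{equation}
On $\G_{j+1}$, the Schwarz inequality and \eqref{claim} give
$$
L_j^{-2}\int_{I_j}\|\varrho_{L_j}^3u_s\|_2^2ds\le2L_j^{-2}\tn{\varrho_{L_j}^3u}_j^2\le C\Lambda_j^4\,t_j^{-1+18\gamma/5}.
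$$
We also know that $\log E_\nu[f_j^2]\le2n/t_j$: for $j=0$ because there are at most $2^{nN}$ configurations, and for $j\ge1$ by induction. By the Markov property and Proposition \ref{smooth},
$$
\log E_\nu[f_{j+1}^2]\le C\Lambda_j^4\,t_j^{-1+18\gamma/5}+C\Lambda_jt_j^{-1/2}+2n\,e^{-c\Lambda_j^2}/t_j .
$$
For small $\delta_0$ this is at most $K_{j+1}$.

\smallskip
{\it Step 4. Probabilities.} By H\"older's inequality and \eqref{noise}, for $p\ge4$ the variable $\tn{\nabla_N\varrho_R^3X}_j$ has $L^p(\P)$ norm at most $C(p)\ell_j^{-1/p}(t_j/R)^{1/2}$. Taking $p=30/\gamma$ gives $\P(\mathcal N_j^c)\le Ct_j$.

The event $\mathcal E_0$ is certain. For $j\ge1$, Lemma \ref{excess} gives $\P_\nu(\mathcal E_j^c)\le Ce^{-2K_j}$. For the averaged condition in $\mathcal E_j$, we use here Jensen's inequality with the convex function $x\mapsto\exp\{(81+x)^{1/4}\}$. Then \eqref{dens} and the Schwarz inequality give
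$$
\P(\G_j\cap\mathcal E_j^c)\le e^{K_j/2}\,\P_\nu(\mathcal E_j^c)^{1/2}\le Ce^{-K_j/2}\le Ct_j .
$$
Summing over $j$, we find $\P(\G_m^c)\le C\delta$.

\smallskip
{\it Step 5. The height at time $\delta=t_m$.} Let $r=r_{m-1}$. The second inequality in \eqref{heat} bounds $\|\varrho_r^3y_\delta\|_\infty$ by $CNt_0$ plus the sums \eqref{window}, with $s=\delta$, $R=r$ and exponent $-1/2$ in place of $-3/4$. On $\G_m$, the indices $i\le m-2$ give at most $C\delta^{9\gamma/5}$, by \eqref{mass}. The index $m-1$ gives at most $C(\Lambda_m\delta^{9\gamma/5}+\delta/r+rK_m)$, where the term with $Z^2$ is bounded by the Schwarz inequality. Hence $\|\varrho_r^3y_\delta\|_\infty\le C\delta^\gamma$.

Put $b=1/2-\gamma/4$. Let $\G$ be the subset of $\G_m$ on which $[h_\delta]_b\le C_2K_m^{1/2}$, and on which $|\varrho_r^3X_\delta|\le\delta^{1/8}$ at all points of a fixed $r$-net with at most $C/\delta$ points. For large $C_2$, the bounds \eqref{holder}, \eqref{dens} and \eqref{noise} with $p=16$ show that $\P(\G_m\setminus\G)\le C\delta$. Part (a) follows from \eqref{dens}, and the second bound in (b) holds since $b>1/4$.

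On $\G$, the height $h_\delta$ varies by at most $CK_m^{1/2}r^b\le C\delta^{\gamma/4}$ over distances of order $r$, and $P_\delta h_0$ by at most $Cr^\alpha$. Thus \eqref{duhamel} gives $\|h_\delta-P_\delta h_0\|_\infty\le C\delta^{\gamma/4}$. Finally, $\Pi_vP_\delta h_0(\cdot+v\sqrt N\delta)$ differs from $\Pi_vh_0$ by at most $C\delta^{\alpha/2}$. This proves (b). \qed

\section{Proofs of the Boltzmann-Gibbs principles and the smoothing estimate}\label{sec:blocks}

Here $E=E_\nu$, and we may assume that $g\ge0$ and $E[g^2]=1$, except in Subsection \ref{lastBG}.

\subsection{Averages over a block}

For an interval $B$, let $m_B=|B|^{-1}\sum_{x\in B}\xi_x$ and
$$
\Xi_B=1+|B|^2D_B(g)+|B|\,E[g^2|m_B|^2].
$$

\begin{lem}\label{block}
{\rm(a)} Fix $A\ne\emptyset$. If $|a_x|\le1$, and $a_x=0$ unless $A+x$ lies in $B$, then
$$E\Big[g^2\Big(\sum_xa_x\xi_{A+x}\Big)^2\Big]\le C(A)|B|\,\Xi_B .$$

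{\rm(b)} Let $k=NR$. Suppose that $B$ contains the $3k$-neighborhood of an interval $B_0$, with $k\le|B_0|\le|B|\le C'k$. Then
$$
\Xi_B\le C(C')\Big(1+k^2D_B(g)+\sum_{x\in B_0}E\big[g^2|\varrho_R^3\xi(x)|^2\big]\Big).
$$
\end{lem}

\begin{proof}
Suppose that $U$ changes by at most $b$ when two sites of $B$ in the same lane are exchanged. Reveal the occupation variables in $B$ one at a time. The conditional laws given the two possible values of the next variable can be coupled so as to differ by one exchange. Azuma's inequality therefore gives $E[\exp\{c(U-E[U|\F_B])^2/(b^2|B|)\}|\F_B]\le2$. By the entropy inequality and \eqref{LSI},
\begin{equation}\label{conc}
E\big[g^2(U-E[U|\F_B])^2\big]\le Cb^2|B|\big(1+|B|^2D_B(g)\big).
\end{equation}
In (a), $b\le C$. Comparing sampling with and without replacement gives $|E[\xi_{A+x}|\F_B]|\le C(|m_B|+1/|B|)$, and the claim follows. In (b), the components of $\varrho_R^3\xi(x)$ have $b\le C/k$, and their conditional means are those of $m_B$. Apply \eqref{conc} and average over $x\in B_0$.
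\end{proof}

\subsection{Proof of Proposition \ref{BGexp}}

We combine integration by parts with concentration, in the spirit of Jara and Menezes \cite{JM}. If $U$ does not depend on $\eta^i_y,\eta^i_{y+1}$, then for any $f$,
\begin{equation}\label{ibp}
E[fU(\xi^i_y-\xi^i_{y+1})]=-\tfrac12E[U(\xi^i_y-\xi^i_{y+1})\nabla^i_yf].
\end{equation}
For $f=g^2$ and $\lambda>0$, this is at most $\frac\lambda2E[(\nabla^i_yg)^2]+C\lambda^{-1}E[g^2U^2]$.

Let $k=Nr$, and divide $\T_N$ into intervals $B_0$ with lengths in $[k,2k]$. Then $N^{-2}\langle\psi,F\rangle$ is a sum, over the $B_0$ and over finitely many terms of $\hat J$, of expressions
$$
\sum_{x\in B_0}a_x\xi_{A+x}\quad(|A|\ge2)\qquad\text{or}\qquad\sum_{x\in B_0}a_x(\xi^i_{x+y}-\xi^i_{x+y+1}).
$$
Here $|a_x|\le C\vartheta$, with $\vartheta=N^{-2}\sup_{B_0}\omega\le c_0k^{-2}$.

Consider the first kind. Let $(x_*,i)$ be a rightmost point of $A$, and $A'=A\setminus\{(x_*,i)\}$. Let $B_1$ consist of the $k$ sites just to the right of $B_0+x_*$. Telescoping $\xi^i_{x+x_*}-m^i_{B_1}$ gives
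$$
\sum_{x\in B_0}a_x\xi_{A+x}=m^i_{B_1}\sum_{x\in B_0}a_x\xi_{A'+x}+\sum_yU_y(\xi^i_y-\xi^i_{y+1}),\qquad
U_y=q_y\sum_{x\in B_0,\,x+x_*\le y}a_x\xi_{A'+x},
$$
where $q_y$ is the fraction of $B_1$ lying strictly to the right of $y$. At most $3k$ values of $y$ occur, and $U_y$ does not depend on $\eta^i_y,\eta^i_{y+1}$. Let $B$ be an interval of length $Ck$ which contains all sites involved and the $3k$-neighborhood of $B_0$. By Lemma \ref{block}(a), the Schwarz inequality and \eqref{ibp},
$$
E\Big[g^2\sum_{x\in B_0}a_x\xi_{A+x}\Big]\le C\vartheta\,\Xi_B+\lambda D_B(g)+C\lambda^{-1}k^2\vartheta^2\,\Xi_B .
$$
Expressions of the second kind obey the same bound, directly by \eqref{ibp}. Take $\lambda=c_0$. By Lemma \ref{block}(b), the right side is at most
$$
Cc_0D_B(g)+C\vartheta\Big(1+\sum_{x\in B_0}E\big[g^2|\varrho_r^3\xi(x)|^2\big]\Big),
$$
with $C$ independent of $c_0$. The intervals $B$ have bounded overlap, so for small $c_0$ the Dirichlet forms add up to at most $D(g)$. The values of $\omega$ on $B_0$ are comparable, and $\sum_{x\in B_0}|\varrho_r^3\xi(x)|^2$ is the integral of $|\varrho_r^3u|^2$ over the corresponding arc. Multiplying by $N^2$ finishes the proof. \qed

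\subsection{Proof of Proposition \ref{smooth}}

We first prove a logarithmic Sobolev inequality with a defect. It is essential that the defect contains no factor $\log N$.

\begin{lem}\label{defect}
For $L$ as in Proposition \ref{smooth},
$$\Ent_\nu(g^2)\le C\big\{L^2N^2D(g)+L^{-1}+E[g^2\|\varrho_L^3u\|_2^2]\big\}.$$
\end{lem}

\begin{proof}
Let $k=NL$ and $\mu=g^2\nu$. Divide $\T_N$ into intervals $B_1,\dots,B_p$ with lengths in $[k,2k]$. Put $S_l=\sum_{x\in B_l}\xi_x$ and $T_l=S_1+\dots+S_l$, so that $T_p=0$. Let $T=(T_1,\dots,T_{p-1})$, and let $T^{(l)}$ be $T$ without its $l$th entry.

Given $T$, the blocks are independent under $\nu$. The chain rule for entropy, tensorization and \eqref{LSI} give
$$
\Ent_\nu(g^2)\le Ck^2D(g)+E_\mu\log\mu(T)-E_\mu\log\nu(T).
$$
Conditioning lowers Shannon entropy, so $E_\mu\log\mu(T)\le\sum_{l<p}E_\mu\log\mu(T_l|T^{(l)})$. The vector $T^{(l)}$ is measurable with respect to $\F_{B_l\cup B_{l+1}}$, and it determines the $\nu$-law of $T_l$ given that $\sigma$-field. By convexity of relative entropy and \eqref{LSI},
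$$
E_\mu\log\mu(T_l|T^{(l)})\le E_\mu\log\nu(T_l|T^{(l)})+Ck^2D_{B_l\cup B_{l+1}}(g).
$$

It remains to compare explicit weights. Let $\pi$ be the Bernoulli measure with densities $\rho$. For a block with between $k$ and $4k$ sites, Stirling's formula shows that every possible value $S$ of its sum has probability $\pi(S)$ between $ck^{-n/2}e^{-C|S|^2/k}$ and $Ck^{-n/2}$. Also $\pi(T_p=0)\le Ck^{-n/2}$. Hence
\begin{align*}
\nu(T_l|T^{(l)})&=\frac{\pi(S_l)\pi(S_{l+1})}{\pi(S_l+S_{l+1})}\le Ck^{-n/2}e^{C|S_l+S_{l+1}|^2/k},\\
\nu(T)&=\frac{\prod_l\pi(S_l)}{\pi(T_p=0)}\ge c^pk^{-n(p-1)/2}e^{-C\sum_l|S_l|^2/k}.
\end{align*}
The terms in $\log k$ cancel, and we obtain
$$
\Ent_\nu(g^2)\le Ck^2D(g)+C\sum_{l=1}^p\big(1+E[g^2|S_l|^2]/k\big).
$$
Since $p\le1/L$, both parts of Lemma \ref{block}, applied to the $3k$-neighborhood of each $B_l$, give the result.
\end{proof}

We pass from this inequality to a bound on the density by an argument of Davies-Simon type \cite{DaS}. Let $\mathcal U=L^{-2}\|\varrho_L^3u\|_2^2$, and solve $\partial_sf_s=\mathcal L_N^*f_s-\mathcal Uf_s$ with $f_0=f$, which we may assume nonzero. By the Feynman-Kac formula, $f'\le e^bf_t$ and $E[f_s]\le1$. Put $H(s)=\log E[f_s^2]$ and $g=f_s/E[f_s^2]^{1/2}$. Then
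$$
H'=-2\big(N^2D(g)+E[\mathcal Ug^2]\big),\qquad\Ent_\nu(g^2)\ge-2\log E[g]\ge H,
$$
where we used Jensen's inequality under $g^2\nu$. Lemma \ref{defect} now reads $H'\le-cL^{-2}(H-C/L)$. Integrating this proves the proposition. \qed

\subsection{Proof of Proposition \ref{BG2}}\label{lastBG}

We use the telescoping method of \cite{GJSi}, together with the Kipnis-Varadhan inequality for time dependent functions \cite[Lemma 4.3]{CLO}:
\begin{equation}\label{KV}
\E_\nu\Big[\sup_{t\le T}\Big|\int_0^t\Phi_s(\eta_s)ds\Big|^2\Big]\le C\int_0^T\sup_g\frac{E[\Phi_sg]^2}{N^2D(g)}\,ds .
\end{equation}
By Stirling's formula, the marginal of $\nu$ on at most $N/2$ sites is bounded by a constant times that of $\pi$, under which the monomials are orthonormal.

Write $\langle\varphi_s,F\rangle=\sum_x\psi_x\cdot\hat J(\tau_x\eta)$, with $\psi$ bounded. By \eqref{ibp}, the linear part of $\hat J$ contributes at most $C/N$ to the supremum in \eqref{KV}.

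Let $C/N\le a\le1/10$, $k=\lceil Na\rceil$ and $q_x=\int_{x/N}^{(x+1)/N}G_a$. For a monomial $\xi_A$ in $\hat J$ with $|A|\ge2$, form a random set $A'$ by giving each point of $A$ an independent position with law $q$ in its own lane, conditioned on the points being distinct. Let $\bar\xi_A$ be the average of $\xi_{A'}$.

One can pass from $A$ to $A'$ in $|A|$ moves, each sliding one point along a segment of length at most $2k$ which contains no other point in that lane. If the point is in lane $i$, the move changes $\sum_x\psi_x\xi_{A+x}$ by $\sum_yU_y(\xi^i_y-\xi^i_{y+1})$. Here $U_y$ is a combination, with bounded coefficients, of at most $2k$ translates of a nonconstant monomial, and it does not depend on $\eta^i_y,\eta^i_{y+1}$. So $E[|U_y|^2]\le Ck$. By \eqref{ibp} and convexity, replacing $\xi_A$ by $\bar\xi_A$ costs at most $CNk/N^2\le Ca$ in the supremum in \eqref{KV}.

Next, $\sum_x\psi_x\bar\xi_A(\tau_x\eta)$ has $L^2(\nu)$ norm at most $CNk^{-|A|/2}\le C/a$. For fixed $a$, this tends to zero if $|A|\ge3$. If $A$ has two points, in lanes $i$ and $i'$, then
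$$
N\bar\xi_A=\big(1+O(k^{-1})\big)\Big\{(G_a*u^i)(0)\,(G_a*u^{i'})(0)-\delta_{ii'}N\sum_xq_x^2(\xi^i_x)^2\Big\},
$$
and $N\sum_xq_x^2(\xi^i_x)^2\to\|G_a\|_2^2$ in $L^2(\nu)$. The quadratic monomials thus add up to $Q_a(u)$ in the limit, which proves \eqref{BGa}.

The same bounds show that the left side of \eqref{BGb} is at most $C(|t-s|a+|t-s|^2a^{-2})$. It is enough to consider small $|t-s|$. Take $a=|t-s|^{1/3}$ if this is at least $C/N$, and use $|F|\le CN$ otherwise. \qed

\section{Trilinear condition and examples}\label{sec:tri}

The next statement was used to define the limit. Its analogue for zero-range processes under (FC) is in \cite[Section 6]{BFS}.

\begin{prop}\label{tri}
The matrix $V$ is symmetric, and $\bar\Gamma$ satisfies the trilinear condition.
\end{prop}

\begin{proof}
Let $\tilde f(\rho')$ be the mean of a local function $f$ under the Bernoulli measure with densities $\rho'$. Average (INV) under the product measure with densities $\rho'+xb$ at site $x$, where $b\in\R^n$ is small. At first order in $b$, (LOC) gives $\tilde c_i=\partial_i\tilde\phi$. Put $\Psi(w)=2\tilde\phi((\rho_i+\sqrt{\chi_i}\,w_i)_i)$ and $\theta_i=(1-2\rho_i)/\sqrt{\chi_i}$. Then
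$$
j^i(w)=(1+\theta_iw_i-w_i^2)\,\partial_i\Psi(w).
$$
So $V$ is the Hessian of $\Psi$ at zero plus a diagonal matrix, and is symmetric. At second order,
$$
w\cdot\Gamma(w',w')=\mathsf T(w,w',w')+\sum_i\theta_iw_iw'_i(Vw')_i
$$
for a totally symmetric trilinear form $\mathsf T$. On the range of $\Pi_v$, the last sum comes from the form $v\sum_i\theta_iw_iw'_iw''_i$, which is totally symmetric as well.
\end{proof}

\begin{exa}
Let $c_i=b_i+\frac12\sum_{l\ne i}\kappa_{il}(\eta^l_0+\eta^l_1)$, with $\kappa$ symmetric. This is a weakly asymmetric version of the multi-lane model of Popkov and Salerno \cite{PS}. Condition (INV) holds with $\phi=\sum_ib_i\eta^i_0+\sum_{i<l}\kappa_{il}\eta^i_0\eta^l_0$. With two lanes, Theorem \ref{main}(ii) applies for all parameters and all rational densities.
\end{exa}

\begin{exa}
For lanes $i,k,l$, not necessarily distinct, let $\phi_0=\xi^i_0\xi^k_2\xi^l_4$. Then
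$$
\phi_0-\phi_0\circ\tau_1=\xi^i_0\xi^k_2(\xi^l_4-\xi^l_5)+\xi^i_0(\xi^k_2-\xi^k_3)\xi^l_5+(\xi^i_0-\xi^i_1)\xi^k_3\xi^l_5 .
$$
Translate each term so that its difference sits on the bond $\{0,1\}$. This defines rates satisfying (LOC) and (INV), with a function $\phi$ that differs from $\phi_0$ by terms of mean zero under every homogeneous Bernoulli measure. Thus $\Psi=2w_iw_kw_l$. Linear combinations give any cubic form $\Psi$, and then $V=0$ and $\Gamma(w,w)=\nabla\Psi(w)$. By Theorem \ref{main}(i), every equation \eqref{KPZ} with trilinear coupling, started from any H\"older continuous profile, is the scaling limit of an exclusion process with deterministic initial data.
\end{exa}

\begin{thebibliography}{99}

\bibitem{ABGS} R. Ahmed, C. Bernardin, P. Gon\c calves, M. Simon, A microscopic derivation of coupled SPDE's with a KPZ flavor. arXiv:1910.03996.

\bibitem{BFS} C. Bernardin, T. Funaki, S. Sethuraman, Derivation of coupled KPZ-Burgers equation from multi-species zero-range processes. {\it Ann. Appl. Probab.} 31 (2021). arXiv:1908.07863.

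\bibitem{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems. {\it Comm. Math. Phys.} 183 (1997).

\bibitem{BM} I. Butelmann, G. R. Moreno Flores, Scaling limit of stationary coupled Sasamoto-Spohn models. arXiv:2112.13810.

\bibitem{CCGO} G. Cannizzaro, P. Cardoso, L. Gr\"afner, A. Occelli, Equilibrium fluctuations for a multi-species particle system with long jumps. arXiv:2604.03777.

\bibitem{CGMO} G. Cannizzaro, P. Gon\c calves, R. Misturini, A. Occelli, From ABC to KPZ. {\it Probab. Theory Related Fields} 191 (2025).

\bibitem{CLO} C.-C. Chang, C. Landim, S. Olla, Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$. {\it Probab. Theory Related Fields} 119 (2001).

\bibitem{DS} H. Da Cunha, M. Sasada, Stationary fluctuations for an exclusion process with mass and energy conservation. arXiv:2606.01937.

\bibitem{DaS} E. B. Davies, B. Simon, Ultracontractivity and the heat kernel for Schr\"odinger operators and Dirichlet Laplacians. {\it J. Funct. Anal.} 59 (1984).

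\bibitem{DT} A. Dembo, L.-C. Tsai, Weakly asymmetric non-simple exclusion process and the Kardar-Parisi-Zhang equation. {\it Comm. Math. Phys.} 341 (2016).

\bibitem{FSS} P. L. Ferrari, T. Sasamoto, H. Spohn, Coupled Kardar-Parisi-Zhang equations in one dimension. {\it J. Stat. Phys.} 153 (2013).

\bibitem{FH} T. Funaki, M. Hoshino, A coupled KPZ equation, its two types of approximations and existence of global solutions. {\it J. Funct. Anal.} 273 (2017).

\bibitem{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems. {\it Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem{GJS} P. Gon\c calves, M. Jara, S. Sethuraman, A stochastic Burgers equation from a class of microscopic interactions. {\it Ann. Probab.} 43 (2015).

\bibitem{GJSi} P. Gon\c calves, M. Jara, M. Simon, Second order Boltzmann-Gibbs principle for polynomial functions and applications. {\it J. Stat. Phys.} 166 (2017).

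\bibitem{GPP} L. Gr\"afner, N. Perkowski, S. Popat, Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions. arXiv:2411.07680.

\bibitem{GuJ} M. Gubinelli, M. Jara, Regularization by noise and stochastic Burgers equations. {\it Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem{GP} M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation. {\it Probab. Theory Related Fields} 178 (2020).

\bibitem{HM} M. Hairer, J. Mattingly, The strong Feller property for singular stochastic PDEs. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018).

\bibitem{Ha} K. Hayashi, Derivation of coupled KPZ equations from interacting diffusions driven by a single-site potential. arXiv:2208.05374.

\bibitem{HMW} R. Huang, K. Matetski, H. Weber, Scaling limit of a weakly asymmetric simple exclusion process in the framework of regularity structures. arXiv:2505.00621.

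\bibitem{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem{LY} T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks. {\it Ann. Probab.} 26 (1998).

\bibitem{PS} V. Popkov, M. Salerno, Hydrodynamic limit of multichain driven diffusive models. {\it Phys. Rev. E} 69 (2004).

\bibitem{Y1} K. Yang, Fluctuations for some non-stationary interacting particle systems via Boltzmann-Gibbs principle. arXiv:2204.08456.

\bibitem{Y2} K. Yang, KPZ equation from ASEP plus general speed-change drift. arXiv:2409.10513.

\end{thebibliography}

\end{document}
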